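\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}{Question}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\val}{\operatorname{val}}

\title{Bridge First, Then Peel: Steiner Point Removal with\\ Distortion Polynomial in the Excluded Minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Steiner point removal problem asks for a minor of a weighted graph that keeps only a given set of terminals and approximates their distances. Chang, Conroy, Le, Milenkovi\'c, Solomon, and Than~\cite{CCLMST24} solved it in $K_r$-minor-free graphs with distortion $2^{O(r\log r)}$. To our knowledge no polynomial bound was known, even in terms of treewidth.

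We obtain distortion $O(r^8)$. We borrow the Steiner graph used in the recent onion-peeling embedding of $k$-outerplanar graphs~\cite{CCELV26}, and show that contracting its shortest-path forest already removes the Steiner points. Its clusters come from a new shortcut partition with polynomial parameters, in which nearby clusters are bridged before each layer is peeled. The same approach gives distortion $O(\log^4 g)$ for Euler genus $g$ and $O(d^4)$ for doubling dimension $d$. These last two bounds are optimal up to the exponent.
\end{abstract}

\section{Introduction}

Let $G$ be an edge-weighted graph with a set $T$ of $k$ \emph{terminals}. A solution to the \emph{Steiner point removal} (SPR) problem with \emph{distortion} $\alpha$ is an edge-weighted minor $M$ of $G$ with vertex set $T$ such that
\[
d_G(s,t)\le d_M(s,t)\le \alpha\cdot d_G(s,t)\qquad\forall s,t\in T.
\]
Since $M$ is a minor, it inherits the planarity, genus, or treewidth bound of $G$. Gupta~\cite{Gup01} introduced the problem and achieved distortion $8$ for trees, which is tight~\cite{CXKR06}.

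\paragraph{General graphs.}
A sequence of papers~\cite{KKN15,Che18,Fil19} brought the distortion for arbitrary graphs down to $O(\log k)$. Chen and Tan~\cite{CT24} proved a lower bound of $\widetilde\Omega(\sqrt{\log k})$. A bound independent of $k$ must therefore use some structure of $G$.

\paragraph{Minor-free graphs.}
Filtser~\cite{Fil20} reduced SPR to the construction of \emph{scattering partitions}, in which a short shortest path meets few clusters. This gave a bound polynomial in the pathwidth, and later a constant for series-parallel graphs~\cite{HL22}. Chang et al.~\cite{CCLMST24} used the weaker \emph{shortcut partitions}, in which the two ends of a short path need only be a few clusters apart. They obtained distortion $2^{O(r\log r)}$ for all $K_r$-minor-free graphs.

Much more is known if one accepts a random minor. Englert et al.~\cite{EGKRTT14}, combined with the decompositions of Conroy and Filtser~\cite{CF25}, give \emph{expected} distortion $O(\log r\log\log r)$. The contrast suggests that the exponential loss for a single minor is avoidable.

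\begin{question}\label{q:minor}
Does SPR on $K_r$-minor-free graphs admit distortion polynomial in $r$?
\end{question}

\paragraph{Genus and doubling dimension.}
The instances of~\cite{CT24} have $k^{O(1)}$ vertices. They thus give lower bounds of $\widetilde\Omega(\sqrt{\log g})$ for Euler genus $g$ and $\widetilde\Omega(\sqrt d)$ for doubling dimension $d$. For genus, the theorem of~\cite{CCLMST24} gives $2^{O(\sqrt g\log g)}$. Doubling graphs have good scattering partitions~\cite{Fil20}, but the reduction in~\cite{Fil20} needs them for induced subgraphs, which may fail to be doubling.

\begin{question}\label{q:other}
Does SPR admit distortion polynomial in $\log g$? Polynomial in $d$?
\end{question}

\subsection{Our Contribution}

We answer both questions affirmatively.

\begin{theorem}\label{thm:main}
For every edge-weighted $K_r$-minor-free graph and every set of terminals, an SPR solution with distortion $O(r^8)$ exists and can be found in deterministic polynomial time.
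\end{theorem}

In particular, graphs of treewidth $w$ admit distortion $O(w^8)$. The main ingredient is the following partition; Section~\ref{sec:prelim} has the definition. The hop bound in~\cite{CCLMST24} is $2^{O(r\log r)}$.

\begin{theorem}\label{thm:partition}
Every edge-weighted $K_r$-minor-free graph has a $(120r^2,13r^2)$-shortcut partition at every scale, computable in polynomial time. Moreover, the shortcut for a path $P$ uses only clusters that meet $P$.
\end{theorem}

\begin{theorem}\label{thm:other}
SPR has a solution with distortion $O(\log^4 g)$ on graphs of Euler genus at most $g$, for $g\ge2$. It has a solution with distortion $O(d^4)$ on graphs whose metric has doubling dimension at most $d$, for $d\ge1$.
\end{theorem}

Hence the optimal distortions in Question~\ref{q:other} are $(\log g)^{\Theta(1)}$ and $d^{\Theta(1)}$. We do not determine the optimal dependence on $r$. It lies between $\widetilde\Omega(\sqrt{\log r})$ and $O(r^8)$.

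\subsection{Technical Ideas}

\paragraph{What we take from onion peeling.}
Chang, Conroy, Eliot, Le, and Vinayak~\cite{CCELV26} turned an exponential bound for $k$-outerplanar graphs into a polynomial one by emptying, in a single step, everything enclosed by a layer of terminals. They form clusters whose diameters are proportional to their distance from the terminals. They join the clusters into a \emph{Steiner graph} whose edge weights include that distance. Using shortcut partitions, they then show that the Steiner graph preserves every vertex-to-terminal distance \emph{deterministically}. Finally, they call SPR as a black box.

We use this emptying step, though not the halving recursion around it. Our observation is that the black box can be dropped. By the deterministic bound, each edge of the Steiner graph is heavy enough to pay for moving both of its ends to their nearest terminals. So the step can be used to \emph{solve} SPR. We also replace the separately clustered rings of~\cite{CCELV26} by one rescaling of the edges, a discrete form of the quasihyperbolic metric~\cite{GP76}. All scales are then handled by one partition of one graph, which is what makes the doubling case accessible.

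\paragraph{Where the exponential comes from.}
The partition of~\cite{CCLMST24} refines the cop decomposition of~\cite{And86,AGGNT19}. It repeatedly carves out a connected \emph{supernode} adjacent to all supernodes bordering the current region. When a region loses contact with a supernode, a buffer layer is peeled off the region and given to its neighbors. To shortcut a path, one breaks it at the oldest supernode it meets and recurses on $O(r)$ subpaths. The recursion has depth $O(r)$.

\paragraph{Bridge first, then peel.}
We keep the supernodes and a simplified form of the buffers, and add one new step. Just before a layer is peeled, we reserve short \emph{bridges} that make nearby clusters adjacent. Now follow a short path from an endpoint that is still unassigned to its first assigned vertex, the \emph{blocker}. Whenever the blocker changes, it moves to an adjacent cluster in a younger supernode. All these supernodes belong to one clique minor, so the blocker changes fewer than $r$ times, and no recursion is needed.

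The difficulty is that a bridge can bring its cluster close to another cluster and so call for another bridge. We show that each cluster has only $O(r^2)$ possible targets, which stops this chain reaction.

\subsection{Notations and Preliminaries}\label{sec:prelim}

Graphs are finite and undirected, with positive edge weights $w$. The input graph is connected, and $r\ge3$. The \emph{length} of a path is its total weight. The \emph{strong diameter} of a vertex set is the diameter of the subgraph it induces. Two disjoint vertex sets are \emph{adjacent} if an edge joins them. Given a partition into \emph{clusters}, the \emph{cluster graph} has a node for each cluster and an edge, called a \emph{hop}, for each adjacent pair. A metric has \emph{doubling dimension} at most $d$ if every ball is covered by $2^d$ balls of half the radius.

We use the following variant of a definition from~\cite{CCLMST24}. Let $\Delta,h\ge1$. A \emph{$(\Delta,h)$-shortcut partition at scale $\gamma$} is a partition of the vertices such that:
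\begin{itemize}
\item every cluster has strong diameter at most $\Delta\gamma$;
\item for every path $P$ of length at most $\gamma$, the clusters containing the ends of $P$ are joined by a path of at most $h$ hops, each of whose clusters is within distance $\Delta\gamma$ of $P$. We call this path a \emph{shortcut} for $P$.
\end{itemize}

\section{The Big Picture}

Write $D(v)=d_G(v,T)$. The procedure below has parameters $\Delta$ and $h$.

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\textsc{RemoveSteinerPoints}$(G,T)$:
\begin{enumerate}
\item Let $\widetilde G$ be $G-T$, where edge $uv$ has weight $w(uv)/\min\{D(u),D(v)\}$.
\item Take a $(\Delta,h)$-shortcut partition of $\widetilde G$ at scale $1/\Delta$. Add a singleton cluster for each terminal to obtain a partition $\cC$ of $V(G)$. Pick a vertex $x_C$ in each $C\in\cC$.
\item Let the \emph{Steiner graph} $G_S$ be the cluster graph of $\cC$ in $G$, with weights
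\[
\omega(C,C')=d_G(x_C,x_{C'})+D(x_C)+D(x_{C'}).
\]
\item Grow a shortest-path forest in $G_S$ from the terminals. Let $f(C)$ be the terminal at the root of the tree containing $C$.
\item For each $t\in T$, contract the union of the clusters $C$ with $f(C)=t$ into $t$. Give each resulting edge $st$ weight $d_G(s,t)$, and return this graph $M$.
\end{enumerate}
\end{minipage}}
\end{center}

Let $C_u$ denote the cluster containing $u$. The next lemma is our version of the deterministic bound of~\cite{CCELV26}. We prove it in Section~\ref{sec:steiner}.

\begin{lemma}\label{lem:steiner}
There is $K=O(\Delta h)$, with $K\ge1$, such that $d_{G_S}(C_u,C_t)\le K\cdot d_G(u,t)$ for every vertex $u$ and every terminal $t$.
\end{lemma}

\begin{lemma}\label{lem:reduction}
\textsc{RemoveSteinerPoints} returns an SPR solution with distortion $O(\Delta^2h^2)$.
\end{lemma}

\begin{proof}
Clusters are connected and forest edges join adjacent clusters, so $M$ is a minor of $G$. The triangle inequality gives $d_M\ge d_G$ on $T$.

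Since $\omega(C,C')\ge d_G(x_C,x_{C'})$, Lemma~\ref{lem:steiner} applied to $x_C$ and its nearest terminal yields
\[
d_G(x_C,f(C))\le \min_{t\in T}d_{G_S}(C,C_t)\le K\cdot D(x_C).
\]
For an edge $CC'$ of $G_S$, the terminals $f(C)$ and $f(C')$ are equal or adjacent in $M$. Therefore
\[
d_M(f(C),f(C'))\le K\cdot D(x_C)+d_G(x_C,x_{C'})+K\cdot D(x_{C'})\le K\cdot\omega(C,C').
\]
Sum this along a shortest path in $G_S$ between two terminals $s$ and $t$. By Lemma~\ref{lem:steiner} again, $d_M(s,t)\le K\cdot d_{G_S}(C_s,C_t)\le K^2\cdot d_G(s,t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The graph $\widetilde G$ is $K_r$-minor-free, so Theorem~\ref{thm:partition} implements line~2 with $\Delta h=O(r^4)$. Apply Lemma~\ref{lem:reduction}. The other lines clearly take polynomial time.
\end{proof}

\section{Creating a Shortcut Partition by Peeling}

In this section we prove Theorem~\ref{thm:partition}. By scaling the weights and treating components separately, we may assume that $\gamma=1$ and that $G$ is connected. Set $\Lambda=30r^2$.

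\subsection{Step 1: Growing the clusters}

We maintain disjoint connected vertex sets called \emph{supernodes}, each partitioned into connected clusters. Once a vertex is assigned to a cluster it stays there; until then it is \emph{free}. A supernode is \emph{younger} than those created before it. A set of free vertices \emph{sees} a supernode if it is adjacent to it.

The recursive procedure takes a connected component $H$ of the free vertices and a set $\cS$ of supernodes. The first call is \textsc{Peel}$(V(G),\varnothing)$.

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\textsc{Peel}$(H,\cS)$:
\begin{enumerate}
\item \textbf{Update.}
\begin{enumerate}
\item Suppose $H$ sees every supernode in $\cS$. Take a shortest-path tree of $G[H]$ from any root. For each $X\in\cS$, take the tree path from the root to some vertex adjacent to $X$. The root and these paths form the \emph{skeleton} of a new supernode $\eta$, which is split into clusters as described below. Add $\eta$ to $\cS$ and set $\cY=\{\eta\}$.
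\item Otherwise, remove from $\cS$ one supernode $X$ that $H$ does not see. Let $\cY$ be the set of supernodes in $\cS$ younger than $X$.
\end{enumerate}
\item \textbf{Bridge.} Repeat while possible. Find a cluster $C$ of a supernode $Y\in\cY$, and a different cluster $C'$ of a supernode no younger than $Y$, such that $C$ and $C'$ are not adjacent but are joined by a path of length at most $3$ whose interior vertices are free vertices of $H$. Add these interior vertices to $C$.
\item \textbf{Expand.} Grow a shortest-path forest from the union of the supernodes in $\cY$ through the free vertices of $H$, up to distance $1$. Each vertex reached joins the cluster of its root.
\item Call \textsc{Peel}$(H',\cS)$, with its own copy of $\cS$, for each component $H'$ of the free vertices left in $H$.
\end{enumerate}
\end{minipage}}
\end{center}

In line~1(a), we call $H$ the \emph{domain} of $\eta$, written $\dom(\eta)$. The \emph{$\eta$-height} of a vertex of $\dom(\eta)$ is its distance from the root in $G[\dom(\eta)]$. A \emph{window} is an interval $[i\Lambda,(i+1)\Lambda)$ with $i$ an integer. For each window, consider the part of the skeleton whose heights lie in it. Each component of this part is a \emph{seed} and starts a new cluster. In line~2, we call the path a \emph{bridge} of $C$, and $C'$ its \emph{target}.

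\begin{observation}\label{obs:invariants}
In every call, both before and after line~1:
\begin{enumerate}
\item every supernode seen by $H$ belongs to $\cS$;
\item every $X\in\cS$ satisfies $X\cup H\subseteq\dom(X)$;
\item the supernodes in $\cS$ are pairwise adjacent, and hence $|\cS|\le r-1$.
\end{enumerate}
Moreover, every supernode has at most $r-1$ seeds in each window.
\end{observation}

\begin{proof}
A call assigns only vertices of $H$, and only to supernodes in $\cY\subseteq\cS$. It removes a supernode from $\cS$ only if $H$ does not see it. A new supernode is adjacent to all other members of $\cS$. The three properties follow by induction, using that $G$ has no $K_r$ minor. Finally, a skeleton is a union of at most $r-1$ paths along which height increases, and each of them meets a window in a single subpath.
\end{proof}

Line~1(a) assigns at least one vertex, and line~1(b) shrinks $\cS$. Thus the recursion has depth at most $r|V(G)|$. Calls at the same depth have disjoint sets $H$. So the procedure runs in polynomial time and assigns every vertex.

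\subsection{Step 2: Bounding the diameter}

The \emph{radius} of a cluster $C$ is the largest distance in $G[C]$ from a vertex of $C$ to its seed.

\begin{lemma}\label{lem:trace}
At any time, a cluster that has received $b$ bridges has radius at most $3b+r$.
\end{lemma}

\begin{proof}
Let the cluster $C$ belong to supernode $\eta$, and trace a vertex of $C$ back to the seed. A vertex added by a bridge is within distance $3$, inside $C$, of a vertex assigned before that bridge. A vertex added by an expansion is within distance $1$, inside $C$, of a vertex assigned before that expansion.

In both cases the earlier vertex lies in, or is adjacent to, the set $H$ of the current call. It was therefore assigned in that call or in one of its ancestors. So the trace uses each bridge at most once, and uses distinct expansions from a single branch of the recursion.

On one branch, $\eta$ belongs to $\cY$ only when it is created and when an older supernode leaves $\cS$. By Observation~\ref{obs:invariants}, this happens at most $r-1$ times.
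\end{proof}

\begin{lemma}\label{lem:diameter}
Every cluster has radius at most $\Lambda$ and strong diameter at most $4\Lambda=120r^2$.
\end{lemma}

\begin{proof}
A seed is a subtree of a shortest-path tree with heights in one window. So it has a vertex, the one of least height, within distance $\Lambda$ of all its other vertices along the seed. The diameter bound thus follows from the radius bound. Since $3\cdot9r^2+r\le\Lambda$, it suffices by Lemma~\ref{lem:trace} to show that no cluster receives $9r^2$ bridges.

Suppose otherwise, and stop at the first moment that some cluster $C$, of a supernode $\eta$, has $9r^2$ bridges. All clusters still have radius at most $\Lambda$. A bridge makes $C$ adjacent to its target, so the $9r^2$ targets are distinct.

Each target belongs to a supernode $X$ that was in $\cS$ just after $\eta$ was created. There are at most $r-1$ such supernodes, and each satisfies $\dom(\eta)\subseteq\dom(X)$. Let $z$ be the vertex of least $\eta$-height in the seed of $C$. Every vertex of $C$ is within distance $2\Lambda$ of $z$ inside $C$. Going through $C$, the bridge, and the target, we reach the seed of the target from $z$ by a walk in $G[\dom(X)]$ of length at most $2\Lambda+3+\Lambda\le4\Lambda$.

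That seed therefore has a vertex whose $X$-height is within $4\Lambda$ of the $X$-height of $z$. This leaves at most $9$ windows, each containing at most $r-1$ seeds of $X$. Hence there are at most $9(r-1)^2<9r^2$ targets, a contradiction.
\end{proof}

\subsection{Step 3: Counting the hops}

We first describe what a single call does to a short path. This is where it matters that bridging precedes expansion.

\begin{lemma}\label{lem:call}
Let $Q$ be a path of length at most $1$, and consider a call \textsc{Peel}$(H,\cS)$ such that $Q$ meets $H$. Suppose that either $Q\subseteq H$, or the only vertex of $Q$ outside $H$ is an endpoint $x$. Then the following hold at the end of line~3.
\begin{enumerate}
\item At most $4r^2$ clusters meet $Q$, and any two of them are joined by a path in the cluster graph that uses only clusters meeting $Q$.
\item If some vertex of $Q$ is still free, then the clusters meeting $Q$ are pairwise adjacent, and the supernode of $x$ (if $x$ exists) is not in $\cY$.
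\end{enumerate}
\end{lemma}

\begin{proof}
Look at $Q$ at the end of line~2. Its assigned vertices other than $x$ lie in supernodes of $\cY$. Call a maximal subpath of free vertices a \emph{gap}. Say that a cluster \emph{touches} a gap if it contains a neighbor of the gap on $Q$, or if it receives a vertex of the gap in line~3.

We claim that two distinct clusters touching the same gap are adjacent. At the end of line~2 they are joined by a walk of length at most $3$ whose interior vertices are free vertices of $H$. This walk consists of a subpath of $Q$ and at most two paths of the forest in line~3. Both clusters lie in supernodes of $\cS$, and at least one lies in a supernode of $\cY$. Since $\cY$ consists of the youngest members of $\cS$, the pair is eligible for a bridge unless it is already adjacent. Line~2 has ended, so the claim follows.

After line~3, take two consecutive assigned vertices along $Q$. Either they are neighbors on $Q$, or their clusters touch a common gap. This proves the connectivity statement in item~1.

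For the count, fix $Y\in\cY$ and a vertex $q$ of $Q\cap H$. The path $Q\cap H$ lies in $\dom(Y)$. By Lemma~\ref{lem:diameter}, a cluster of $Y$ meeting this path has a seed vertex whose $Y$-height is within $\Lambda+1$ of that of $q$. This leaves at most $4$ windows. Including the cluster of $x$, at most $4(r-1)^2+1\le4r^2$ clusters meet $Q$.

For item~2, note that line~3 assigns the whole of any gap that has a neighbor on $Q$ in a supernode of $\cY$. So if a gap retains a free vertex, its only possible neighbor on $Q$ is $x$, and the supernode of $x$ is not in $\cY$. This gap is then all of $Q\cap H$, so every cluster meeting $Q$ touches it. The claim completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partition}]
Lemma~\ref{lem:diameter} bounds the diameter. Let $P$ be a path of length at most $1$ from $u$ to $v$. All clusters used below meet $P$, and clusters that become adjacent remain adjacent.

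Consider the first call that assigns a vertex of $P$. At its start, $P\subseteq H$. After its line~3, let $x_u$ and $x_v$ be the assigned vertices of $P$ closest along $P$ to $u$ and to $v$. By Lemma~\ref{lem:call}(1), their clusters are at most $4r^2$ hops apart. We show that the clusters of $x_u$ and $u$ are at most $r+4r^2$ hops apart. By symmetry, the total is then at most $12r^2+2r\le13r^2$.

Assume $x_u\ne u$. While $u$ is free, let the \emph{blocker} be the first assigned vertex on $P$ starting from $u$. Initially it is $x_u$, whose supernode is in $\cS$. Only calls with $u\in H$ can change the blocker. To each of them we apply Lemma~\ref{lem:call}, with $Q$ the subpath from $u$ to the blocker.

Suppose such a call leaves $u$ free after line~3. By item~2, the supernode of the blocker is not in $\cY$. This has two consequences.
\begin{itemize}
\item If the blocker changes, it moves into a supernode of $\cY$, which is strictly younger. By item~2, its new cluster is adjacent to its old one.
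\item The call does not remove from $\cS$ the supernode of any blocker so far. Indeed, $H$ sees the supernode of the current blocker. The supernodes of earlier blockers are older, so removing one of them would put the current one in $\cY$.
\end{itemize}
Thus, when the call that assigns $u$ begins, all blockers so far lie in distinct members of $\cS$. There are at most $r-1$ of them, so the last is fewer than $r$ hops from $x_u$. Item~1, applied to this final call, joins the last blocker to $u$ by at most $4r^2$ further hops.
\end{proof}

\section{Distances in the Steiner Graph}\label{sec:steiner}

We return to the notation of Section~2. Near a vertex $u$, the graph $\widetilde G$ looks like $G$ scaled down by $D(u)$.

\begin{observation}\label{obs:rescale}
Let $u$ be a non-terminal.
\begin{enumerate}
\item If $d_{\widetilde G}(u,v)\le\rho$, then $e^{-\rho}D(u)\le D(v)\le e^\rho D(u)$ and $d_G(u,v)\le\rho e^\rho D(u)$.
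\item For $0<\varepsilon\le1$, a path in $G$ from $u$ of length at most $\varepsilon D(u)/2$ avoids $T$ and has length at most $\varepsilon$ in $\widetilde G$.
\end{enumerate}
\end{observation}

\begin{proof}
An edge $yy'$ of weight $\ell$ in $\widetilde G$ satisfies $D(y')\le D(y)+w(yy')\le(1+\ell)D(y)\le e^\ell D(y)$. Multiplying along a shortest path in $\widetilde G$ gives the bounds on $D$, at $v$ and at every vertex of the path. Each edge of this path is then at most $e^\rho D(u)$ times heavier in $G$ than in $\widetilde G$. For item~2, every vertex $y$ of the path has $D(y)\ge D(u)/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:steiner}]
Let $Q$ be a shortest path in $G$ from $u$ to $t$, and set $a_0=u$. Given $a_i\ne t$, let $b_i$ be the last vertex of $Q$ such that $Q[a_i,b_i]$ has length at most $D(a_i)/(2\Delta)$. If $a_i$ is a terminal then $b_i=a_i$, and otherwise $Q[a_i,b_i]$ avoids $T$. Either way $b_i\ne t$. Let $a_{i+1}$ be the vertex after $b_i$, and let $L_i$ be the length of $Q[a_i,a_{i+1}]$. Then $D(a_i)\le2\Delta L_i$ and $\sum_iL_i=d_G(u,t)$. It therefore suffices to prove
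\begin{equation}\label{eq:piece}
d_{G_S}(C_{a_i},C_{a_{i+1}})=O\bigl(h\cdot D(a_i)+L_i\bigr).
\end{equation}

\medskip\noindent\textbf{From $a_i$ to $b_i$.}
There is nothing to do if $a_i$ is a terminal. Otherwise, by Observation~\ref{obs:rescale}(2), $Q[a_i,b_i]$ has length at most $1/\Delta$ in $\widetilde G$, so it has a shortcut of at most $h$ hops. In $\widetilde G$, every cluster on the shortcut has diameter at most $1$ and is within distance $1$ of this subpath. Hence it lies entirely within distance $3$ of $a_i$. By Observation~\ref{obs:rescale}(1), each hop has weight $O(D(a_i))$ in $G_S$.

\medskip\noindent\textbf{From $b_i$ to $a_{i+1}$.}
This takes at most one hop. Every vertex $y$ satisfies $d_G(y,x_{C_y})+D(x_{C_y})=O(D(y))$, trivially for terminals and by Observation~\ref{obs:rescale}(1) otherwise. So the hop has weight at most $L_i+O(D(b_i)+D(a_{i+1}))=O(L_i+D(a_i))$. This proves~\eqref{eq:piece}.
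\end{proof}

\section{Extension to Bounded Genus and Doubling Dimension}

Both parts of Theorem~\ref{thm:other} follow from one lemma. It uses the exponential shifts of Miller, Peng, and Xu~\cite{MPX13} together with the Lov\'asz Local Lemma, a combination that Filtser~\cite{Fil20} applied to doubling graphs. We recall the two tools.
\begin{itemize}
\item (See~\cite{MPVX15}.) Let $\xi_i$ be independent exponential variables of rate $\lambda$, and let $c_i$ be reals. The probability that more than $j$ of the numbers $\xi_i+c_i$ lie within $\rho$ of their maximum is at most $(1-e^{-\lambda\rho})^j$. To see this, condition on the $(j+1)$-st largest value and on which indices exceed it, and use memorylessness.
\item (Local Lemma~\cite{EL75}.) Suppose each of finitely many events has probability at most $p$ and is mutually independent of all but at most $q$ others. If $ep(q+1)\le1$, then with positive probability none of them occurs.
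\end{itemize}

\begin{lemma}\label{lem:centers}
There is an absolute constant $\Delta_0\ge20$ with the following property. Let $N$ be a set of \emph{centers} in a weighted graph, and let $m\ge2$. Suppose that every ball of radius $20\gamma$ contains at most $m$ centers, and that the vertices farther than $\gamma$ from $N$ induce a planar graph. Then the graph has a $(\Delta_0,O(\log^2m))$-shortcut partition at scale $\gamma$.
\end{lemma}

\begin{proof}
Assume $\gamma=1$, write $d(\cdot,\cdot)$ for distance, and let $\lambda=\lceil c\ln m\rceil$ for a large constant $c$. For each center $a$, let $\delta_a$ be $1$ plus an independent exponential variable of rate $\lambda$, and put $\val_a(v)=\delta_a-d(a,v)$. Almost surely there are no ties. The \emph{cell} of $a$ consists of the vertices $v$ at which $\val_a(v)$ is nonnegative and is the largest over all centers. If $v$ is in the cell of $a$, so is every shortest path from $a$ to $v$.

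\medskip\noindent\textbf{Choosing the shifts.}
For each pair of centers with $d(a,b)\le5$, fix a shortest path $P_{ab}$. Mark at most $5\lambda+1$ of its vertices so that every vertex of $P_{ab}$ is within distance $1/\lambda$ of a mark. There are two kinds of bad events.
\begin{itemize}
\item For a center $a$: $\delta_a>2$.
\item For a mark $v$: among the centers within distance $3$ of $v$, more than $8\lambda$ have value at $v$ within $2/\lambda$ of the largest such value.
\end{itemize}
Each has probability at most $e^{-\lambda}$, because $(1-e^{-2})^8<e^{-1}$. Associate the first kind with $a$, and the second with one end of its path. An event depends only on centers within distance $8$ of its associated center. So it is mutually independent of all but $O(\lambda m^2)$ others. For large $c$, the Local Lemma gives shifts that avoid all bad events, and we fix them.

Every cell now has strong diameter at most $4$. If the cell of a center contains a vertex within distance $1/\lambda$ of a mark $v$, then that center is within distance $3$ of $v$, and its value at $v$ is within $2/\lambda$ of the largest. Hence each $P_{ab}$ meets $O(\lambda^2)$ cells.

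\medskip\noindent\textbf{Finding the shortcuts.}
The cells cover all vertices within distance $1$ of $N$, so the rest of the graph is planar. Partition the rest by Theorem~\ref{thm:partition} with $r=5$, and add the nonempty cells as clusters. A path of length at most $5$ that avoids the cells splits into at most six paths of length at most $1$, joined by single edges. Its ends are therefore $O(1)$ hops apart, through clusters that meet it.

Walk along $P_{ab}$, and on reaching a cell, jump to the last vertex of $P_{ab}$ in that cell. This joins the clusters containing $a$ and $b$ by $O(\lambda^2)$ hops, through clusters that meet $P_{ab}$.

Finally, let $P$ have length at most $1$. If $P$ avoids the cells, we are done. Otherwise, let $a$ and $b$ be the centers of the cells containing the first and last cell vertices on $P$. Then $d(a,b)\le5$, and $a$ and $b$ lie in their own cells. The parts of $P$ before and after those two vertices cost $O(1)$ hops, and $P_{ab}$ supplies the remaining $O(\lambda^2)$. Every cluster used is within distance $7$ of $P$.
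\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:other}]
Let $\gamma=1/\Delta_0$. By Lemmas~\ref{lem:centers} and~\ref{lem:reduction}, suitable centers in $\widetilde G$ give distortion $O(\log^4m)$.

\medskip\noindent\textbf{Case 1: Euler genus $g$.}
We use the standard consequence of the tree--cotree decomposition~\cite{Epp03} (see also~\cite{Sid10}): any rooted spanning tree of a connected graph of Euler genus at most $g$ has at most $2g$ root paths whose deletion leaves a planar graph. Apply this to a shortest-path tree in each component of $\widetilde G$. On each of these paths, choose a maximal set of vertices with pairwise distances greater than $\gamma$, and let $N$ be the union of these sets. A ball of radius $20\gamma$ contains at most $41$ centers from each path. Vertices farther than $\gamma$ from $N$ avoid all the paths. So Lemma~\ref{lem:centers} applies with $m=82g$.

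\medskip\noindent\textbf{Case 2: Doubling dimension $d$.}
Let $N$ be a maximal set of vertices with pairwise distances greater than $\gamma$ in $\widetilde G$. No vertex is farther than $\gamma$ from $N$. Consider the centers within distance $20\gamma\le1$ of a vertex $u$ in $\widetilde G$. By Observation~\ref{obs:rescale}, in $G$ they lie within distance $eD(u)$ of $u$ and are pairwise more than $\gamma D(u)/(2e)$ apart. The ratio of these two distances is an absolute constant, so there are $2^{O(d)}$ such centers. So Lemma~\ref{lem:centers} applies with $m=2^{O(d)}$.
\end{proof}

\subsection*{AI Disclosure}
This paper, including its proofs, was written by an AI system and has not been refereed.

\end{document}
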